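\documentclass[11pt,a4paper,oneside,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Span}{span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
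\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Compact polyhedra are stably expansive]{Every compact polyhedron is stably expansive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every compact polyhedron $P$, the product $P\times[0,1]^n$ admits an expansive homeomorphism for all sufficiently large $n$.
In particular, Gottschalk's question on expansive homeomorphisms of the $n$-cell has a positive answer in all but finitely many dimensions.

The homeomorphisms are restrictions of quasi-Anosov diffeomorphisms of products of balls, which we obtain by combining solenoidal models for fixed points with convex integration.
\end{abstract}

\subjclass[2020]{37B05; 37D20, 57R65}
\keywords{expansive homeomorphism, polyhedron, quasi-Anosov diffeomorphism, solenoid, convex integration}

\maketitle
\setcounter{tocdepth}{1}
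\tableofcontents

\section*{Introduction}

This paper concerns the problem of deciding which compact spaces carry an \emph{expansive} homeomorphism, a notion due to W.~R.~Utz~\cite{Utz}.
A homeomorphism $f$ of a compact metric space is expansive if there is $c>0$ such that any two distinct points are moved more than $c$ apart by some iterate $f^j$, $j\in\Z$.
Subshifts, Anosov diffeomorphisms, pseudo-Anosov maps and hyperbolic sets are the standard examples.

The underlying space is known to be restricted in several ways.
R.~Ma\~n\'e proved that it has finite dimension~\cite{Man79}.
The question whether it can be the $n$-cell $[0,1]^n$ goes back to W.~H.~Gottschalk, see~\cite{JU}.
The answer is negative for $n=1$ by work of B.~F.~Bryant~\cite{Bry}, and for $n=2$ by J.~F.~Jakobsen and Utz~\cite{JU}.
It is negative for $n=3$ as well, because K.~Hiraide~\cite{Hiraide} and J.~Lewowicz~\cite{Lew} showed that the $2$-sphere has no expansive homeomorphism.
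Examples on open cells were given by W.~Reddy~\cite{Red}.
For closed cells of dimension $n\ge4$ we know of no answer in the published literature.

A polyhedron presents further difficulties.
Any homeomorphism respects its intrinsic stratification, so one needs expansive dynamics on all the closed strata at once, and these have to fit together along orbits which pass close to several strata.
Our main result says that every such obstruction disappears after multiplication by a cube.

\begin{theoremA}[Theorem~\ref{thm:polyhedra}]\label{thmA}
Let $P$ be a compact polyhedron.
For all sufficiently large $n$, the space $P\times[0,1]^n$ admits an expansive homeomorphism which is isotopic to the identity.
\end{theoremA}

By Ma\~n\'e's theorem the cube cannot be replaced by the Hilbert cube.
Taking $P$ to be a point, we settle Gottschalk's question outside a finite set of dimensions.

\begin{theoremA}[Corollary~\ref{cor:cells}]\label{thmB}
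The $n$-cell admits an expansive homeomorphism for every sufficiently large $n$.
\end{theoremA}

Both statements come from a smooth construction.
A diffeomorphism is \emph{quasi-Anosov} if no nonzero tangent vector has a bounded orbit.
This class was studied by Ma\~n\'e~\cite{Man77}, and its members are expansive.
J.~Franks and C.~Robinson~\cite{FR} found an example which is not Anosov, by gluing a repeller to an attractor of smaller stable dimension.
Restrictions on the supporting manifold were obtained in~\cite{RHUV,FRH}.
We write $\bB^m$ for the closed unit ball of $\R^m$.

\begin{theoremA}[Theorem~\ref{thm:balls}]\label{thmC}
For every $N\geq 1$ there are integers $m_1,\dots,m_{k+1}$ such that, for all sufficiently large $m$, the manifold with corners
\[
\bB^{m_1}\times\dots\times\bB^{m_{k+1}}\times[-1,1]^N\times\bB^m
\]
has a quasi-Anosov diffeomorphism which is isotopic to the identity through diffeomorphisms preserving every face.
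\end{theoremA}

The example of Franks and Robinson is the closest precedent for our proof, and we keep its principle: the stable dimension should drop along every wandering orbit.
A gradient flow behaves in the opposite way.
We start from such a flow nonetheless, and replace each fixed point by a finite family of hyperbolic sets whose stable dimensions lie in a prescribed range.
These sets are built from Smale's solenoids and horseshoes~\cite{Sma67}, using the handle technique of Smale and Shub--Sullivan~\cite{ShS}.

It then remains to remove the tangencies between unstable and stable manifolds.
We reduce this to a homotopy problem by Gromov's convex integration~\cite{Gro}.
The homotopy problem would be easy in the presence of many independent vector fields tangent to all faces, but a ball does not have even one.
This is the reason for the auxiliary factors $\bB^{m_j}$.
Each of them carries Hurwitz--Radon vector fields with a single singular point, and the dynamics is arranged so that these fields are needed only along orbits which avoid the singularity.

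\medskip
Section~\ref{sec:prelim} collects conventions and the standard results that we use.
In Section~\ref{sec:hprinciple} we carry out the convex integration, and in Section~\ref{sec:models} we construct the replacements for fixed points.
These are combined in Section~\ref{sec:balls} to prove Theorem~\ref{thmC}.
Theorems~\ref{thmA} and~\ref{thmB} are deduced in Section~\ref{sec:polyhedra}.

\section{Preliminaries}\label{sec:prelim}

Manifolds and diffeomorphisms are of class $C^\infty$, and $\bT^r=(\R/\Z)^r$.
Corners created by attaching handles are rounded without comment.
A diffeomorphism is \emph{compactly isotopic to the identity} in an open set $U$ if it is the end of an isotopy which starts at the identity and is supported in a compact subset of $U$.
A closed set $W$ is \emph{trapping} for $f$ if $f(W)\subset\Int W$.

\subsection{Cocycles}

Let $M\subset\R^n$ be a product of closed balls, and $f$ a diffeomorphism of $M$.
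A \emph{cocycle} over $f$ is a continuous family of linear isomorphisms $A(p)\colon T_pM\to T_{f(p)}M$.
A \emph{solution} along the orbit of $p$ is a sequence $(w_j)_{j\in\Z}$ with $w_{j+1}=A(f^jp)w_j$.
Let $E^+(p)$ and $E^-(p)$ be the spaces of initial values $w_0$ of the solutions which are bounded for $j\ge0$ and for $j\le0$, respectively.
We call $A$ \emph{quasi-Anosov} if it has no nonzero bounded solution.
The next facts are standard, see~\cite{SaS,Man77}.

\begin{lemma}\label{lem:qa}
Let $A$ be a quasi-Anosov cocycle over $f$.
\begin{enumerate}
\item The sets $E^+$ and $E^-$ are closed in $TM$.
\item Every cocycle over $f$ which is uniformly close to $A$ is quasi-Anosov.
\item If $A=Df$, then $f$ is expansive.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that vectors of $E^+$ converge to a vector outside $E^+$.
The suprema of the corresponding solutions over $j\ge0$ tend to infinity, and so do the times at which half of the supremum is attained.
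Shift each solution to such a time and divide it by its supremum.
A subsequence converges to a nonzero bounded solution, which proves (1).
The same normalization, applied to bounded solutions of cocycles converging to $A$, gives (2).
For (3), apply it to the sequences $f^j(p)-f^j(q)\in\R^n$, for pairs $p\ne q$ whose suprema tend to zero.
Since $M$ is convex, the limit is a solution for $Df$.
\end{proof}

Now let $\Lambda$ be a compact hyperbolic set with splitting $E^s\oplus E^u$ and \emph{stable dimension} $s=\dim E^s$, and suppose that $A=Df$ on $\Lambda$.
The usual cone fields extend to a neighborhood of $\Lambda$.
Hence $\dim E^+(p)\le s$ if the forward orbit of $p$ converges to $\Lambda$, and $\dim E^-(p)\le n-s$ if the backward orbit does.

\begin{lemma}\label{lem:subbundle}
Let $F$ be a continuous $A$-invariant subbundle defined near $\Lambda$, and $(w_j)$ a bounded solution.
\begin{enumerate}
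\item If the orbit converges to $\Lambda$ as $j\to+\infty$ and $E^s\subset F$ on $\Lambda$, then $w_j\in F$ for large $j$.
\item If the orbit converges to $\Lambda$ as $j\to-\infty$, if $F\subset E^s$ on $\Lambda$, and if $w_j\in F$ for large $-j$, then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $\Lambda$, a fixed iterate of $A$ uniformly expands $TM/F$ in the first case, and uniformly contracts $F$ in the second.
\end{proof}

\subsection{Morse decompositions}

A \emph{Morse decomposition} of a compact invariant set $K$ is a sequence $\Lambda_1,\dots,\Lambda_r$ of disjoint compact invariant subsets such that any other orbit in $K$ converges to some $\Lambda_i$ in the past and to some $\Lambda_j$ with $j<i$ in the future.
There is then a \emph{Lyapunov function}, that is, a continuous $\ell\colon K\to\R$ with $\ell|_{\Lambda_i}=i$ and $\ell\circ f<\ell$ elsewhere~\cite{Con}.

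\begin{definition}
A Morse decomposition is \emph{$g$-graded} if each $\Lambda_i$ is hyperbolic, and the stable dimensions satisfy $s_{i+1}\ge s_i+g$.
\end{definition}

\subsection{Immersions and embeddings}\label{sec:tools}

Let $S$ be a compact $k$-dimensional submanifold of a parallelized $n$-manifold, $k<n$, and let $Y$ be another parallelized $n$-manifold.
A germ along $S$ of a local diffeomorphism to $Y$ has a $1$-jet $S\to Y\times\GL_n$.
By the Smale--Hirsch theorem~\cite{Hirsch,EM}, every map $S\to Y\times\GL_n$ is homotopic to such a $1$-jet, and germs with homotopic $1$-jets are regularly homotopic.
Both statements hold relative to a neighborhood of $\partial S$.
If $n\ge2k+2$, general position lets us replace local diffeomorphisms by embeddings and regular homotopies by isotopies.
Shrinking the fibers, we get the same statements for embeddings of a closed tubular neighborhood of $S$.

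We also use the isotopy extension theorem, and the fact that two orientation preserving embeddings $\bB^n\to\R^n$ are isotopic~\cite{Pal}.

\subsection{Families of loops}

The following is the fundamental lemma of convex integration~\cite{Gro,EM}.
Our formulation follows~\cite[Section~3]{MDN}.
The version for a quadrant is obtained from the one for a vector space by pulling back along a retraction and smoothing the section.

\begin{lemma}\label{lem:loops}
Let $V=\R^{n-e}\times[0,\infty)^e$, let $T$ be a finite-dimensional vector space, and let $\Omega\subset V\times T$ be open.
Suppose that every fiber $\Omega_x$ is connected and has $0$ in its convex hull, and that $\Omega$ has a continuous section which vanishes outside a compact set.
Then there is a smooth compactly supported map $\gamma\colon V\times\R/\Z\to T$ with $\gamma(x,t)\in\Omega_x$ and $\int_0^1\gamma(x,t)\,dt=0$.
\end{lemma}

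\section{From cocycles to diffeomorphisms}\label{sec:hprinciple}

Let $M\subset\R^n$ be a product of $\nu$ unit balls, and let $t_i$ be the distance to the boundary in the $i$-th factor.
We call a diffeomorphism $f$ \emph{admissible} if $t_i\circ f=2t_i$ on a collar $\{t_i<\eta\}$, for each $i$.
A cocycle $A$ over $f$ is \emph{admissible} if $dt_i\circ A=2\,dt_i$ on these collars.

\begin{theorem}\label{thm:hprinciple}
Let $f$ be an admissible diffeomorphism with a $(\nu+1)$-graded Morse decomposition of $M$, and let $\Lambda$ be the union of its members.
Suppose that $Df$ is homotopic to a quasi-Anosov cocycle through admissible cocycles which agree with $Df$ on $\Lambda$.
Then $f$ is isotopic to a quasi-Anosov diffeomorphism.
\end{theorem}

\begin{proof}
Write the homotopy as $Df\cdot B_\tau$, where $B_\tau(p)$ is an automorphism of $T_pM$ and $B_0=I$.
Replace $B_\tau$ by $I+\chi(B_\tau-I)$, where $\chi$ vanishes near $\Lambda$ and equals $1$ outside a very small neighborhood of $\Lambda$.
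By Lemma~\ref{lem:qa}(2), we may thus assume that $B_\tau=I$ on an open neighborhood $O$ of $\Lambda$.

Let $\ell$ be a Lyapunov function.
Cover $M\setminus O$ by finitely many small charts $V\cong\R^{n-e}\times[0,\infty)^e$, with closures disjoint from $\Lambda$, such that
\begin{equation}\label{eq:wander}
\sup_{f(V)}\ell<\inf_V\ell.
\end{equation}
We require that $V$ lie in the collars of the $e\le\nu$ boundary hypersurfaces that it meets, and that each of the last $e$ coordinates be a function of the corresponding $t_i$.
Put $T_V=\R^{n-e}\times0$.

We first factor $B_1$ as a finite product of maps of the form
\begin{equation}\label{eq:elementary}
I+b\otimes d\xi,\qquad 1+d\xi(b)>0,
\end{equation}
where $\xi$ is a coordinate of one of the charts $V$, and $b\colon V\to T_V$ is continuous with compact support.
By subdividing the homotopy, it suffices to treat a map $B$ which is close to $I$, equals $I$ on $O$, and fixes $dt_i$ on the $i$-th collar.
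Take a partition of unity $(\chi_\alpha)$ on $M\setminus O$ subordinate to the charts.
The successive quotients of the maps $I+(\chi_1+\dots+\chi_\alpha)(B-I)$ reduce us to the case where $B$ is supported in one chart.
There we replace the columns of $I$ by those of $B$ one at a time, and the successive quotients have the form~\eqref{eq:elementary}.

We now remove these factors one by one, each time composing $f$ with a $C^0$-small diffeomorphism supported in one of the charts.
If the changes are small enough, then $\ell$ remains a Lyapunov function for the same Morse decomposition, and~\eqref{eq:wander} persists.
So let
\[
A=Df\cdot(I+b\otimes d\xi)\cdot C
\]
be quasi-Anosov, where $C$ is the product of the remaining factors, and let $E^\pm$ refer to $A$.
By Lemma~\ref{lem:qa}(1), the condition
\begin{equation}\label{eq:open}
G\,E^-(x)\cap E^+(y)=0
\end{equation}
on triples $(x,y,G)$ with $G$ invertible is open.
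For $x\in V$, let $\Omega_x$ be the set of $v\in T_V$ such that $1+d\xi(v)>0$ and~\eqref{eq:open} holds for $y=f(x)$ and $G=Df(x)(I+v\otimes d\xi)C(x)$.
These are the fibers of an open set, of which $b$ is a section.

To describe $\Omega_x$, put $E=C(x)E^-(x)$, $F=Df(x)^{-1}E^+(fx)$ and $E_0=E\cap\ker d\xi$.
The grading gives $\dim E+\dim F\le n-\nu-1$.
We have $E_0\cap F=0$ because $b(x)\in\Omega_x$.
If $E=E_0$, then~\eqref{eq:open} holds for all $v$.
Otherwise choose $w\in E$ with $d\xi(w)=1$.
Then~\eqref{eq:open} fails only if $w+v\in E_0+F$, and this confines $v$ to an affine subspace of dimension at most $n-\nu-2\le\dim T_V-2$.
In either case $\Omega_x$ is connected and its convex hull contains $0$.

Take $\gamma$ as in Lemma~\ref{lem:loops} and, following the corrugation formula of~\cite{The}, set
\[
h(x)=x+\frac1R\int_0^{R\,\xi(x)}\gamma(x,t)\,dt.
\]
As $R\to\infty$ we have, uniformly in $x$,
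\[
h(x)=x+O(1/R),\qquad Dh(x)=I+\gamma(x,R\xi(x))\otimes d\xi+O(1/R).
\]
For large $R$, the map $h$ restricts on each slice parallel to $T_V$ to a local diffeomorphism which is the identity outside a compact set.
Hence it extends to a diffeomorphism of $M$ supported in $V$.
Replacing $\gamma$ by $\tau\gamma$, $0\le\tau\le1$, gives an isotopy to the identity.

Put $f'=f\circ h$ and $A'=Df'\cdot C$.
Outside $V$ the pair $(f',A')$ agrees with $(f,A)$, and no orbit meets $V$ twice.
Therefore $A'$ is quasi-Anosov provided that $(x,f'(x),A'(x))$ satisfies~\eqref{eq:open} for all $x\in V$.
This holds for large $R$, by the openness of~\eqref{eq:open} and the compactness of the support of $\gamma$.
After the last step we have $C=I$, and the derivative itself is quasi-Anosov.
\end{proof}

\section{Solenoidal models for fixed points}\label{sec:models}

\subsection{Solenoidal sets}

Let $L\ge2$ be an integer.

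\begin{definition}\label{def:solenoidal}
A compact invariant set $\Lambda$ of a diffeomorphism $f$ of $\R^n$ is \emph{$L$-solenoidal} of stable dimension $s$ if the following hold.
\begin{enumerate}
\item There is a continuous frame $e_1,\dots,e_n$ along $\Lambda$ with $Df\,e_i=\alpha_i\,(e_i\circ f)$, where the functions $\alpha_i$ are locally constant, $|\alpha_i|<1$ for $i\le s$, and $|\alpha_i|>1$ for $i>s$.
At each point the $\alpha_i$ are positive, except that $\alpha_s$ and $\alpha_{s+1}$ may both be negative.
\item We have $\dim\Lambda\le n-4$, and $\check H^i(\Lambda;\Z/p)=0$ for all $i\ge1$ and all primes $p$ dividing $L$.
\end{enumerate}
We call $\Lambda$ \emph{positive} if no $\alpha_i$ takes a negative value.
\end{definition}

This class is preserved by passing to $f^{-1}$, by finite disjoint unions with a common stable dimension, and by taking the product with a linear map of $\R$ with multiplier $2$ or $1/2$.
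The purpose of condition (2) is the next lemma, in which $\St_\rho(\R^n)$ denotes the space of linearly independent $\rho$-tuples in $\R^n$.

\begin{lemma}\label{lem:acyclic}
Suppose that $n-\rho\geq 3$ is odd and $n>2\rho$.
Then $\pi_i(\St_\rho(\R^n))$ is finite for $i\le n-2$.
If $L$ is divisible by the orders of these groups and $\Lambda$ satisfies Definition~\ref{def:solenoidal}(2), then the space of maps $\Lambda\to\St_\rho(\R^n)$ is connected and simply connected.
\end{lemma}

\begin{proof}
The Stiefel manifold is $(n-\rho-1)$-connected.
As $n-\rho$ is odd, its rational cohomology is an exterior algebra on generators of degree at least $\min(2(n-\rho)+1,n-1)=n-1$.
Finiteness follows from Serre's rational Hurewicz theorem.
For $k=1,2$, the obstructions to extending a map from $\Lambda\times\partial\bB^k$ to $\Lambda\times\bB^k$ lie in the groups $\check H^{i+1-k}(\Lambda;\pi_i)$ with $i\ge3$.
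These vanish for dimensional reasons if $i+1-k>n-4$.
Otherwise $\pi_i$ is finite, and they vanish by the cohomological assumption.
\end{proof}

\subsection{Changing the index of a handle}

Let $W'\subset W=W'\cup H$ be trapping sets for a diffeomorphism $f$, where
\[
H=\bT^r\times[-1,1]^b\times[-1,1]^s\qquad(r\ge0,\ b\ge1,\ s\ge3)
\]
is a handle attached to $W'$ along $\bT^r\times\partial[-1,1]^b\times[-1,1]^s$.
We use coordinates $(\theta,u,y,z)$, where $z$ consists of the last three.
They extend to $|u|_\infty<1+\delta$ for some small $\delta$, and in this chart $W'$ is given by $|u|_\infty\ge1$.

\begin{definition}
The handle $H$ is \emph{straight} if there are finitely many disjoint rectangular boxes $Q_j\subset(-1,1)^b$ such that $f$ is given on $\bT^r\times Q_j\times[-1,1]^s$ by
\begin{equation}\label{eq:straight}
f(\theta,u,y,z)=(\Gamma_j\theta,\ \lambda_j(u),\ \mu y,\ S_jz+c_j(\theta)),
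\end{equation}
and maps the rest of $H$ into $\Int W'$.
Here $\Gamma_j$ is a diagonal matrix whose entries are positive multiples of $L$, $\lambda_j\colon Q_j\to[-1,1]^b$ is an affine bijection with diagonal linear part, $0<\mu<1$, and $S_j$ is a diagonal contraction.
The diagonal entries of $\lambda_j$ and $S_j$ are positive, except that the first one of $\lambda_j$ and the last one of $S_j$ may both be negative.
\end{definition}

\begin{lemma}\label{lem:straight}
The maximal invariant set $\Lambda$ of a straight handle is $L$-solenoidal of stable dimension $s$.
\end{lemma}

\begin{proof}
The coordinate fields of $u$, $y$ and $z$ are already eigenvectors in the required sense.
We replace $\partial/\partial\theta_i$ by $\partial/\partial\theta_i+\zeta_i$, where $\zeta_i\colon\Lambda\to\R^3$ solves $(\Gamma_j)_{ii}\,\zeta_i\circ f=S_j\zeta_i+\partial c_j/\partial\theta_i$ over $Q_j$.
A continuous solution exists by the contraction principle, and (1) follows after reordering.

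The itinerary through the $Q_j$ maps $\Lambda$ onto a zero-dimensional space.
An orbit in $\Lambda$ is determined by its itinerary and its $\theta$-coordinates, so each fiber is an inverse limit of copies of $\bT^r$ under the maps $\Gamma_j$.
Such a fiber has dimension $r$, and no cohomology modulo $p$ in positive degrees.
Hurewicz's dimension inequality and the Vietoris--Begle theorem give (2).
\end{proof}

The same argument shows that the attractor of a solenoidal embedding $(\theta,v)\mapsto(L'\theta,\varepsilon v+c(\theta))$ of $\bT^r\times[-1,1]^s$ is positive and $L$-solenoidal, if $L$ divides $L'$ and $s\ge4$.

The next step trades a stable direction for an expanding circle, without creating any other invariant set.

\begin{proposition}\label{prop:raise}
Let $H$ be straight with $s\ge6$.
There is a diffeomorphism $h$ with $h(W')\subset W'$, compactly isotopic to the identity in $\Int W\setminus f(W')$ and supported arbitrarily close to $H$, with the following property.
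There is a handle
\[
H'=\bT^{r+1}\times[-1,1]^b\times[-1,1]^{s-1}\subset H
\]
such that $h\circ f$ maps $W$ into the interior of $W'\cup H'$, and $H'$ is straight for $h\circ f$.
\end{proposition}

\begin{proof}
Choose $\delta$ so small that the chart misses $f(W')$.
The variable $y$ has $k=s-3\ge3$ components.
Take an embedding $\iota\colon\bT^1\times\R^{k-1}\to(-1,1)^k$ whose derivative is null-homotopic in $\GL_k^+$, which can be arranged by twisting the normal framing of a circle.
Let $\cT$ be its image, with coordinates $(\vartheta,y')$.
We define $H'$ by the condition $y\in\cT_1=\iota(\bT^1\times[-1,1]^{k-1})$.

Let $Z\subset(-1,1)^3$ be a compact cube which contains the $z$-coordinates of all points of $f(W)\cap H$.
First compose $f$ with a diffeomorphism of the chart which changes only $y$, and equals $y\mapsto y/\mu$ where $|u|_\infty\le1$, $y\in\mu\cT_1$ and $z\in Z$.
This replaces $\mu y$ by $y$ in~\eqref{eq:straight} for $y\in\cT_1$.
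Let $K$ be the compact set of $(y,z)$-coordinates of the points of $H$ in the new image of $W$.

We now work in the space $(-1-\delta,1+\delta)\times(-1,1)^s$ of the variables $(u_1,y,z)$, whose dimension is at least $7$.
Put $Y=\{|u_1|>1\}\cup\{y\in\cT\}$ and $Q=[-1,1]\times\cT_1\times Z$, and fix disjoint closed intervals $I_1<I_2<I_3$ in $(-1,1)$.
We claim that there is a diffeomorphism $R$, compactly isotopic to the identity, such that
\begin{enumerate}
\item[(a)] $R$ maps $\{|u_1|\ge1\}$ into itself, and $[-1,1]\times K$ into $Y$;
\item[(b)] on the part of $Q$ over $I_i$ we have
\[
R(u_1,\vartheta,y',z)=(\kappa_i(u_1),\ d_i\vartheta,\ y',\ \varepsilon\diag(1,1,\epsilon_i)z+c'_i(\vartheta)),
\]
and $R$ maps the rest of $Q$ into $\{|u_1|>1\}$.
\end{enumerate}
Here $(\epsilon_1,\epsilon_2,\epsilon_3)=(1,-1,1)$ and $(d_1,d_2,d_3)=(L,2L,L)$.
The map $\kappa_i\colon I_i\to[-1,1]$ is the affine bijection with sign $\epsilon_i$, the $c_i'$ are disjoint embedded circles in $(-1,1)^3$, and $\varepsilon$ is so small that the three formulas define disjoint embeddings.

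To prove the claim, first move $[-1,1]\times K$ and $Q$ into $\{y\in\cT\}$ by a diffeomorphism which preserves $u_1$ and acts on these sets as a homothety in $y$ with image in a small ball.
Then multiply $u_1$ by $1+\delta/2$.
Let $e_0$ be the resulting embedding of $Q$, and put $Y_0=Y\cap\{|u_1|\le1+\delta/2\}$.
This space consists of two contractible ends joined by a tube with the homotopy type of a circle, so $Y_0\simeq S^2$.

The derivatives of $e_0$ and of the three maps in (b) have positive determinant, and they are null-homotopic along the circle $\bT^1$, by the choice of $\iota$.
By Section~\ref{sec:tools}, we can therefore join these three maps within the two ends to obtain an embedding $e_1\colon Q\to Y_0$ which satisfies (b) and agrees with $e_0$ near $u_1=\pm1$.
Compare the $1$-jets of $e_0$ and $e_1$ along the core annulus of $Q$, relative to its boundary.
The difference of the two maps to $Y_0$ is measured by an element of $\pi_2(Y_0)=\Z$, which is
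\[
\epsilon_1d_1+\epsilon_2d_2+\epsilon_3d_3=0.
\]
Since $\pi_2(\GL^+)=0$, the difference of the derivatives is measured by an element of $\pi_1(\GL^+)=\Z/2$, and we make it vanish by the choice of one of the joining pieces.
Hence $e_0$ and $e_1$ are isotopic in $Y_0$ relative to a neighborhood of $u_1=\pm1$.
Extend this to an isotopy with compact support in $\Int Y_0$, ending in $R_1$.

Finally, realize the stretching of $u_1$ by a compactly supported diffeomorphism which preserves $(y,z)$ and does not decrease $|u_1|$.
We let it be the full stretching for $|u_1|\le1$ over a compact set of $(y,z)$ which accounts for the images of $K$ and $Q$ and for the support of $R_1$.
Then it sends $\{|u_1|\ge1\}$ off that support.
The composite $R$ of the three maps satisfies (a) and (b).

Apply $R$ for all values of $\theta$ and of $(u_2,\dots,u_b)\in[-1,1]^{b-1}$, and cut it off outside this range by means of its isotopy.
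The cutoff takes place within $\Int W'$.
Now $W$ is mapped into the union of $\Int W'$ and $\{y\in\cT\}$.
To finish, compose with a diffeomorphism which changes only $y'$ and equals a strong contraction $y'\mapsto\mu'y'$ on a large compact set.
The resulting map sends $W$ into the interior of $W'\cup H'$.
By (b), it has the form~\eqref{eq:straight} on $H'$ over the boxes $\lambda_j^{-1}(I_i\times[-1,1]^{b-1})$, and sends the rest of $H'$ into $\Int W'$.
\end{proof}

If $H$ is straight for $f^{-1}$, with respect to the closed complements of $W$ and $W'$ and with the two cubes interchanged, we can apply the proposition to $f^{-1}$.
This increases the stable dimension by one.

\subsection{Self-embeddings of balls}

By a \emph{$(g,L)$-sink} we mean an orientation preserving embedding of a closed ball into its interior, whose maximal invariant set has a $g$-graded Morse decomposition into $L$-solenoidal sets, the first of which is positive and contains a fixed point.
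We construct them first with bounded unstable dimensions, and then with bounded stable dimensions.

\begin{proposition}\label{prop:small}
Given $g$ and $j\ge5$, there is $q$ with the following property.
For all $d\ge3q$ and all $L$, there is a $(g,L)$-sink of dimension $d$ whose unstable dimensions lie in $[j,q]$, that of the first set being $q$.
\end{proposition}

\begin{proof}
Choose $q=2^t$ with $q-g(t+1)\ge j$.
Let $L'$ be a multiple of $L$ and of the orders of the stable stems $\pi_1^s,\dots,\pi_q^s$.
Embed $W_0=\bT^q\times[-1,1]^{d-q}$ in $\R^d$ with null-homotopic derivative.
By Section~\ref{sec:tools}, a solenoidal self-embedding $(\theta,v)\mapsto(L'\theta,\varepsilon v+c(\theta))$ of $W_0$ extends to a diffeomorphism $f$ of $\R^d$.
Below we replace $f$ by a power several times, and change $L'$ accordingly.
This does not affect the straightness of handles.

We enlarge $W_0$ to trapping sets $W_1\subset\dots\subset W_{t+1}$ by attaching ordinary handles, which kill the homology of $\bT^q$ in the successive ranges of degrees
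\[
\{1\},\quad\{2\},\quad\{3,4\},\quad\{5,\dots,8\},\quad\dots,\quad\{2^{t-1}+1,\dots,2^t\}.
\]
Suppose that the next range begins with $r$, that $W_{i-1}$ is $(r-1)$-connected, and that $H_l(\bT^q)\to H_l(W_{i-1})$ is bijective for $l\ge r$.
We claim that, after passing to a power, for each $l$ in this range there are classes $\beta\in\pi_l(W_{i-1})$ which give a basis of $H_l$ and satisfy
\begin{equation}\label{eq:eigen}
f_*\beta=(L')^l\beta.
\end{equation}
This is clear for $r=1$.
Otherwise $l\le2r-2$, so $\pi_l(W_{i-1})$ is a stable homotopy group.
A torus is stably a wedge of spheres, hence the Hurewicz map is onto.
Its kernel $G$ is filtered by subquotients of the groups $H_p(W_{i-1};\pi^s_{l-p})$ with $r\le p<l$.
These are finite, and $f_*$ acts on them as $(L')^p=0$.
After passing to a power we thus have $f_*G=L'G=0$.
For any $\beta$ we have $f_*\beta=(L')^l\beta+\gamma$ with $\gamma\in G$, and then $f_*^2\beta=(L')^{2l}\beta$.
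This proves the claim.

The manifold $W_{i-1}$ has a spine of dimension at most $q+1$.
By general position, the classes $\beta$ bound disjoint embedded discs in its complement.
Attach handles along them to obtain $W_i$, which satisfies the inductive hypothesis.
Since $\pi_{l+1}(\R^d,W_{i-1})\cong\pi_l(W_{i-1})$, equation~\eqref{eq:eigen} says that the image under $f$ of each core is homotopic, relative to its boundary, to a disc which runs $(L')^l$ times across the same handle in the positive direction, and otherwise lies in $\Int W_{i-1}$.
General position turns these homotopies into an isotopy of $f$ which is fixed on $W_{i-1}$.
We then shrink the images of the handles towards the images of their cores, and linearize along the crossings, as in~\cite{ShS}.
We take all linear parts to be positive scalars on each of the two cubes, and all translations to be along the last coordinate axes.
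As a result, for each new handle $H$ the set $W_{i-1}\cup H$ is trapping, and $H$ is straight for $f$.
It is also straight for $f^{-1}$ if its index is at least $3$.

The last manifold $W_{t+1}$ is contractible with simply connected boundary, so it is a ball~\cite{Sma62}.

For each handle $H$ of the $i$-th stage, apply Proposition~\ref{prop:raise} repeatedly, either to $f$ or to $f^{-1}$, until its unstable dimension equals $q-gi\geq 5$.
Each application changes $f$ only at points outside $W_{i-1}$ which are mapped into the interior of $W_{i-1}\cup H$, and their images remain there.
Points of other handles of the same stage which were mapped into $\Int W_{i-1}$ still are.
So the $W_i$ and the sets $W_{i-1}\cup H$ remain trapping, and the other handles are not affected.
The required Morse decomposition consists of the solenoid in $W_0$, followed by the unions of the maximal invariant sets of the handles of each stage.
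\end{proof}

\begin{proposition}\label{prop:large}
Let $q$ be given by Proposition~\ref{prop:small} for $j=g+5$, and let $d\ge3q$.
For all $n\ge d+3$ and all $L$, there is a $(g,L)$-sink of dimension $n$ whose stable dimensions lie in $[d-q+3,d+2]$, that of the first set being $d-q+3$.
\end{proposition}

\begin{proof}
Let $\phi_0\colon B_0\to\Int B_0$ be the sink of Proposition~\ref{prop:small}, and $c_0=0$.
We construct balls
\[
B_k=(\bT^k\times B_0)\cup H_1\cup\dots\cup H_k
\]
of dimension $d+k$, with disjoint handles $H_l=\bT^{k-l}\times[-1,1]^2\times[-1,1]^{d+l-2}$.
We also construct orientation preserving local diffeomorphisms $\phi_k\colon B_k\to\Int B_k$ and small maps $c_k\colon B_k\to\R^3$, such that
\begin{itemize}
\item the map $(\phi_k,c_k)$ is injective;
\item on $\bT^k\times B_0$ we have $\phi_k(\theta,w)=(L\theta,\phi_0(w))$, and $c_k$ depends only on $\theta$;
\item over each of $L$ disjoint squares in $H_l$ we have $\phi_k(\theta,u,y)=(L\theta,\lambda_j(u),y/2)$ with $\lambda_j$ a positive homothety onto $[-1,1]^2$, and $c_k$ depends only on $\theta$; the rest of $H_l$ is mapped into the interior of $\bT^k\times B_0$.
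\end{itemize}

To pass from $k$ to $k+1$, define on $\bT^1\times B_k$
\[
\phi_{k+1}(\vartheta,w)=(L\vartheta,\phi_k(w)),\qquad c_{k+1}(\vartheta,w)=c_k(w)+\varepsilon(\cos2\pi\vartheta,\sin2\pi\vartheta,0).
\]
The pairs $w\ne w'$ with $\phi_k(w)=\phi_k(w')$ form a compact set, so $(\phi_{k+1},c_{k+1})$ is injective for small $\varepsilon$.
Attach a $2$-handle $H_{k+1}$ along $\bT^1\times\{w_0\}$, where $w_0\in\partial B_k$ lies away from the old handles.
The result $B_{k+1}$ is a ball.
We choose the framing so that the product parallelization extends over the handle.

The derivative of $\phi_{k+1}$ is constant along the attaching circle, and the image of this circle is homotopic in $\bT^{k+1}\times B_0$ to $L$ times the circle.
Define $\phi_{k+1}$ near $L$ squares in the core by the required formula.
By the Smale--Hirsch theorem, it extends to a local diffeomorphism near the whole core which sends the remaining part into the interior of $\bT^{k+1}\times B_0$.
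Let $c_{k+1}$ take distinct constant values near the squares, and extend it generically over the rest of the core.
The core has dimension $2$, and the image of $\bT^1\times B_k$ has codimension $3$ in $B_{k+1}\times\R^3$.
Hence $(\phi_{k+1},c_{k+1})$ is injective on the union of $\bT^1\times B_k$ and the core.
Being an immersion, it is injective on a neighborhood of this union.
Taking $H_{k+1}$ thin enough completes the induction.

Now put $k=n-d-3$.
For small $\varepsilon$, the map $f(w,z)=(\phi_k(w),\varepsilon z+c_k(w))$ embeds $B_k\times[-1,1]^3$ into its interior.
On the trapping set $W'=\bT^k\times B_0\times[-1,1]^3$ it is the product of $\phi_0$ and a solenoidal embedding.
This gives a $g$-graded Morse decomposition in $W'$ into $L$-solenoidal sets, with stable dimensions between $d-q+3$ and $d-g-2$.
Each handle $H_l\times[-1,1]^3$ is straight with respect to $W'$, of stable dimension $d+l+1$.
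Reduce all these dimensions to $d+2$ by Proposition~\ref{prop:raise}.
An orbit which leaves one of these handles enters $W'$, so the union of their maximal invariant sets can be appended as the last member of the Morse decomposition.
\end{proof}

\subsection{Models for linear maps}

Let $D$ be a diagonal linear map of $\R^n$ whose entries are $2$ or $1/2$, and let $E_D$ be its contracting subspace.
A \emph{$(g,L)$-model} for $D$ is a diffeomorphism $f=h\circ D$, with $h$ compactly isotopic to the identity, such that the union of the bounded orbits of $f$ has a $g$-graded Morse decomposition into $L$-solenoidal sets.
By conjugating with a homothety we can make the support as small as we wish.

\begin{theorem}\label{thm:models}
Given $g$, for every sufficiently large $a$ there is $b\ge a$ such that the following holds for all sufficiently large $n$, all $D$ and all $L$.
\begin{enumerate}
\item There is a $(g,L)$-model for $D$ with stable dimensions in $[a,b]$.
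\item Suppose that $\dim E_D\ge b$, and let $\cC\subset E_D$ be a nonempty open cone.
Then the model can be chosen so that $\Lambda_1$ is positive of stable dimension $a$, and every unbounded orbit which converges in the future to some $\Lambda_i$ with $i>1$ lies in $\cC$ at all large negative times.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with two observations.
First, a sink on $\bB^n$ extends to a model for $D=\frac12I$.
Indeed, it agrees on $\bB^n$ with $h_1\circ D$, where $h_1$ is compactly isotopic to the identity in the interior of some large ball $R\bB^n$.
Compose with a compactly supported radial diffeomorphism which does not increase norms, fixes the image of $\bB^n$, and maps $R\bB^n$ into $\bB^n$.
Then all bounded orbits lie in $\bB^n$.

Second, let $h\circ D$ be a model with isotopy $(h_\tau)$, and let $D'$ be another diagonal map as above.
If $\chi$ is a compactly supported function which equals $1$ near the origin, then
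\begin{equation}\label{eq:suspend}
(w,w')\mapsto(h_{\chi(w')}(Dw),\ D'w')
\end{equation}
is a model for $D\times D'$.
Its bounded orbits are those of $h\circ D$, and its stable dimensions are larger by $\dim E_{D'}$.

Let $q$ be as in Proposition~\ref{prop:large}, let $a\ge2q+4$, and put $s=\dim E_D$.
Let $q'$ be given by Proposition~\ref{prop:small} for $j=a$, and set $b=a+q+q'$.

If $s<a+q$, apply Proposition~\ref{prop:small} in dimension $n-s\ge3q'$.
The inverse of the resulting model is a model for $2I$ with stable dimensions in $[a,q']$, and~\eqref{eq:suspend} gives (1).

If $s\ge a+q$, apply Proposition~\ref{prop:large} in dimension $s-1$ with $d=a+q-4$.
After a conjugation, the fixed point in $\Lambda_1$ is the origin.
We may assume that the isotopy $(h_\tau)$ fixes the origin as well, by correcting it with compactly supported translations.
Add one contracting coordinate by~\eqref{eq:suspend}.
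This gives a model $f$ for $\frac12I$ on $E_D$, with stable dimensions in $[a,a+q-1]$, in which the new coordinate axis lies in the basin of the attractor $\Lambda_1$.
This basin is open and invariant, and $f=\frac12I$ near infinity.
Therefore the basin contains all points of large norm whose direction lies in a certain open cap of the unit sphere.

Choose an isotopy $(\psi_\tau)$ of this sphere such that $\psi_1$ maps the complement of the cap into $\cC$.
Let $\Theta$ be the norm preserving diffeomorphism which is the identity on a large ball, runs through $\psi_\tau$ on a shell, and acts by $\psi_1$ on all larger spheres.
It commutes with $\frac12I$ near infinity, and so do the maps obtained from shorter parts of the isotopy.
Thus $\Theta f\Theta^{-1}$ is again a model, and it has property (2).
Adding the expanding coordinates by~\eqref{eq:suspend} preserves this property, because they vanish on every orbit which is bounded in the future.
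\end{proof}

\section{Quasi-Anosov diffeomorphisms of products of balls}\label{sec:balls}

Fix $N\ge1$, and put $k=3^{N+1}$.
We consider
\[
X=[-1,1]^N\times\bB^m,\qquad M=\bB^{m_1}\times\dots\times\bB^{m_{k+1}}\times X,
\]
and write $x_j$ for the coordinate in $\bB^{m_j}$.
There are $\nu=N+k+2$ factors, and we set $g=\nu+1$.
The dimensions $m_j\ge2$ and $m\ge2$ will be chosen in Section~\ref{sec:dimensions}.

\subsection{A gradient-like map}

We use two vector fields on a ball.
Each is the sum of a radial field and a spherical one.
The spherical part is a nonnegative function of $|x|$ times the north--south field on the sphere.
It vanishes for $|x|\le1/4$, and the function equals $1$ for $|x|\ge1/3$.
For the field of \emph{sink type}, the radial part has an attracting zero at the center and a repelling one at $|x|=1$.
For the field of \emph{source type}, it has repelling zeros at the center and at $|x|=1$, and an attracting one at $|x|=1/2$.
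We normalize the fields so that their time-one maps double the distance to the boundary on a collar, and are linear with multipliers $2^{\pm1}$ in coordinates near each zero.
At the center these are the standard coordinates.
On $[-1,1]$ there is no spherical part.

On $X$ take the product of the fields of sink type.
It has $k$ zeros $p_1,\dots,p_k$, which we number so that they form a Morse decomposition.
We say that $p_i$ has \emph{height} $2i$.

Now add the factors $\bB^{m_j}$ one at a time, for $j=k+1,k,\dots,1$, identifying the previous manifold with $\{x_j=0\}$.
The new field is a skew product over the previous one.
Its component in $\bB^{m_j}$ is a convex combination of the two fields above, with coefficients depending smoothly on the base point.
We take it to be of sink type near $p_1,\dots,p_{j-1}$, and of source type near all other zeros of the base.
Let $\cS_j$ be the set of new zeros, those with $x_j\ne0$, and give them the height $2j-1$.
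Let $\phi$ be the time-one map of the final field on $M$.
It is admissible and preserves each set $\{x_j=0\}$.

\begin{lemma}\label{lem:order}
The fixed points of $\phi$ form a Morse decomposition in which they appear in the order
\[
\cS_1,\ p_1,\ \cS_2,\ p_2,\ \dots,\ \cS_k,\ p_k,\ \cS_{k+1}.
\]
The cardinality of $\cS_j$ does not depend on $m,m_1,\dots,m_{k+1}$.
\end{lemma}

\begin{proof}
Consider the step which adds $\bB^{m_j}$.
Near a zero of the base, the fiber field does not depend on the base point.
Hence every orbit converges to a zero in each direction.
If both limits lie in $\{x_j=0\}$, they are ordered as in the base.
If both lie in $\cS_j$, they respect the lexicographic order given by the base and then by the fiber.
An orbit with $x_j\ne0$ can approach $\{x_j=0\}$ in the future only over a zero where the fiber field is of sink type, and these have height at most $2j-2$.
It can do so in the past only where the field is of source type, and these zeros have height at least $2j$.
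The last assertion is clear.
\end{proof}

\subsection{Choice of dimensions and models}\label{sec:dimensions}

We assign an interval $[a_z,b_z]$ to every fixed point $z$, in the order of Lemma~\ref{lem:order}, and choose the $m_j$ along the way.
Put $r_0=0$ and $r_j=m_1+\dots+m_j$.

In each case $b_z$ is the number which Theorem~\ref{thm:models} associates with $a_z$.
For the first point, $a_z$ is any number allowed by that theorem.
For a later point $z\in\cS_j$ we take $a_z=b_{z'}+g$, where $z'$ is its predecessor.
Once the last point $z'$ of $\cS_j$ has been treated, we put $\rho_j=b_{z'}+3-r_{j-1}$, and choose a multiple $m_j$ of $2^{\rho_j}$ with $m_j\ge b_{z'}+g$.
If $j\le k$, we continue with
\[
a_{p_j}=r_j.
\]
Consecutive intervals are then at distance at least $g$.

Let $m$ be any sufficiently large integer.
Each fixed point $z$ lies in an open face of some dimension $n_z\ge m-1$.
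It has a chart with coordinates $(w,t)\in\R^{n_z}\times[0,\infty)^e$, where $t$ consists of boundary distances, in which $\phi(w,t)=(D_zw,2t)$.
Let $\rho_z\in\{b_z+2,b_z+3\}$ be such that $n_z-\rho_z$ is odd.
Choose $L$ so that Lemma~\ref{lem:acyclic} applies to all the pairs $(n_z,\rho_z)$.

By the Hurwitz--Radon theorem, $\R^{m_j}$ has anticommuting orthogonal complex structures $J_1,\dots,J_{\rho_j}$.
Choose a smooth map $\omega_j\colon\bB^{m_j}\setminus\{0\}\to S^{m_j-1}$ which equals $x/|x|$ for $|x|\ge1/4$.
For $|x|\le1/8$ we require it to be constant along rays, and to take a constant value $\omega_j^0$ on some nonempty open cone $\cC_j$.
On $\{x_j\ne0\}$ we get the orthonormal vector fields
\[
v_{j,l}=J_l\,\omega_j(x_j)\in\R^{m_j}\qquad(1\le l\le\rho_j),
\]
which are tangent to the level sets of the boundary distances on the collars.
Define subbundles of $TM$, indexed by their ranks, by
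\[
F_{r_{j-1}+l}=\R^{m_1}\oplus\dots\oplus\R^{m_{j-1}}\oplus\Span(v_{j,1},\dots,v_{j,l})\qquad(0\le l\le\rho_j).
\]
This bundle is defined everywhere if $l=0$, and on $\{x_j\ne0\}$ otherwise.
The bundles are nested wherever they are defined.

For each $z$ choose a $(g,L)$-model for $D_z$ with stable dimensions in $[a_z,b_z]$.
At $p_i$ the factors $\bB^{m_j}$ with $j>i$ are contracted, and $m_{k+1}\ge b_{p_i}$.
So there we can use part (2) of Theorem~\ref{thm:models}, for the cone defined by $x_{i+1}\in\cC_{i+1}$.
Insert these models in the charts by formula~\eqref{eq:suspend} with $w'=t$, and call the resulting diffeomorphism $f$.

More precisely, we first fix small coordinate cubes $U_z$, and then make the modifications in much smaller neighborhoods of the points $z$.
An orbit which leaves $U_z$ follows the linear map away from $z$, so a Lyapunov function of $\phi$ shows that it can afterwards meet only cubes of earlier fixed points.
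Thus each orbit meets the cubes in decreasing order, and each cube during a single interval of time.
The normal directions to the faces are expanded, so they do not change the stable dimensions.
Consequently $f$ is admissible, and the solenoidal sets of all the models form a $g$-graded Morse decomposition of $M$.
We denote their union by $\Lambda$, and put $\Lambda_z=\Lambda\cap U_z$.

\subsection{A quasi-Anosov cocycle}

In the chart at $z$ we use a field $\sigma$ of $\rho_z$-frames tangent to $\R^{n_z}$.
For $z\in\cS_j$, it consists of the standard basis of $F_{r_{j-1}}$ followed by $v_{j,1},v_{j,2},\dots$.
For $z=p_i$, it consists of the standard basis of $F_{r_i}$ followed by the constant vectors $J_1\omega^0_{i+1},J_2\omega^0_{i+1},\dots$.
The first $l$ vectors span $F_l$ in the following situations:
\begin{equation}\label{eq:agree}
z\in\cS_j,\ l\ge r_{j-1};\qquad z=p_i,\ l=r_i;\qquad z=p_i,\ l>r_i,\ x_{i+1}\in\cC_{i+1}.
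\end{equation}

\begin{lemma}\label{lem:transport}
There is a homotopy $(A_\tau)$ of admissible cocycles over $f$ with $A_1=Df$, such that $A_0\sigma=\sigma\circ f$ on each $U_z$, and $A_0$ preserves all the bundles $F_l$ at points outside the cubes.
\end{lemma}

\begin{proof}
On $\bB^{m_j}\setminus\{0\}$ choose a metric connection for which $\omega_j$ and the $v_{j,l}$ are parallel, and which is pulled back from the sphere for $|x|\le1/8$.
Within this last region, interpolate by a radial cutoff so that it becomes the standard connection near the center.
Parallel transport along rays is the identity there.
As the flow is radial in this region, the $v_{j,l}$ are parallel along all flow lines.
On the factors of $X$ do the same with the single field $x/|x|$, and give $M$ the product connection.
The cubes being small, $\sigma$ is parallel on a neighborhood of $U_z$ and of its image.

Let $(f_\tau)$ be the isotopy from the identity to $f$ given by the flow followed by the isotopies of the models.
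Let $A_\tau(p)$ be $Df_\tau(p)$ followed by parallel transport along the remaining track from $f_\tau(p)$ to $f(p)$.
On the $i$-th collar, $dt_i\circ A_\tau$ is a positive multiple of $dt_i$.
Rescale the radial direction near the boundary to make this multiple equal to $2$.
This affects neither $A_1$ nor the asserted properties of $A_0$.
\end{proof}

Call an integer $l\le\rho_z$ \emph{regular} for $z$ if it is not the stable dimension of a nonpositive member of the model at $z$.

\begin{proposition}\label{prop:flag}
The cocycle $Df$ is homotopic, through admissible cocycles equal to $Df$ on $\Lambda$, to a cocycle $A$ with the following properties.
Outside the cubes, $A=A_0$.
For each $z$ there are nested subbundles $F^z_l$, $l\le\rho_z$, in the chart, such that
\begin{enumerate}
\item $F_l^z$ is spanned by the first $l$ vectors of $\sigma$ outside a small neighborhood of $\Lambda_z$;
\item on a member of $\Lambda_z$ of stable dimension $s$ we have $F^z_s=E^s$;
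\item $A$ preserves $F_l^z$ at the points of $U_z$ whenever $l$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be a function which equals $1$ near $\Lambda$ and is supported in the interiors of the cubes, and put $A'(p)=A_{\chi(p)}(p)$.
This cocycle is homotopic to $Df$ in the required way, and we modify it in each cube.
In this proof, supports are compact subsets of the relative interior of $U_z$, and frames take values in $\St_{\rho_z}(\R^{n_z})$.

Let $e=(e_1,\dots,e_{\rho_z})$ be the frame on $\Lambda_z$ given by Definition~\ref{def:solenoidal}.
By Lemma~\ref{lem:acyclic} it is homotopic to $\sigma|_{\Lambda_z}$.
So there is a homotopy, supported near $\Lambda_z$, from $\sigma$ to a frame field $\sigma'$ which equals $e$ on $\Lambda_z$.
Let $F_l^z$ be the span of the first $l$ vectors of $\sigma'$.
Then (1) and (2) hold.

The matrix $\diag(\alpha_1,\dots,\alpha_{\rho_z})$ is locally constant on $\Lambda_z$.
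Join each of its finitely many values to $I$ by first undoing the negative signs, if there are any, by a rotation in the coordinates $s$ and $s+1$, and then moving through positive diagonal matrices.
With cutoff functions, these paths give an extension $\Psi\colon U_z\to\GL_{\rho_z}$ which is null-homotopic with compact support, and which preserves $\R^l$ for every regular $l$.

The frame fields $A'\sigma'$ and $(\sigma'\circ f)\Psi$ agree on $\Lambda_z$.
Both are homotopic with compact support to $\sigma\circ f$; for the first one, deform $\sigma'$ to $\sigma$ and $\chi$ to $0$.
The resulting homotopy between them restricts to a loop of maps on $\Lambda_z$, and this loop is contractible by Lemma~\ref{lem:acyclic}.
By homotopy extension we can therefore make the homotopy stationary on $\Lambda_z$.
Lift it through the bundle $\GL_{n_z}\to\St_{\rho_z}(\R^{n_z})$, with a lift which is stationary wherever the homotopy is.
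Letting $\GL_{n_z}$ act on the $w$-directions, we obtain an admissible deformation of $A'$ to a cocycle $A$ with $A\sigma'=(\sigma'\circ f)\Psi$.
This gives (3).
\end{proof}

\begin{proposition}\label{prop:formal}
The cocycle $A$ is quasi-Anosov.
\end{proposition}

\begin{proof}
Put $l_z=a_z-1$ for $z\in\cS_j$, and $l_z=a_z=r_i$ for $z=p_i$.
These integers are regular, in the second case because the first member of the model is positive.
We have $F^z_{l_z}\subset E^s$ on $\Lambda_z$, and $l_z\ge b_{z'}+1$ for all $z'$ preceding $z$.

Let $(w_j)$ be a bounded solution.
If its orbit lies in $\Lambda$, then it vanishes by hyperbolicity.
Otherwise the orbit goes from a member $\Lambda^-$ of the model at some $z^-$ to an earlier member $\Lambda^+$ of the model at some $z^+$.
Let $s$ be the stable dimension of $\Lambda^+$.
Put $l=s$ if $z^+$ is one of the $p_i$ and $\Lambda^+$ is the first member of its model, and $l=s+1$ in all other cases.
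Then $l$ is regular.
By Lemma~\ref{lem:subbundle}(1) and invariance, $w_j\in F^{z^+}_l$ as long as the orbit is in $U_{z^+}$.

If $z^-=z^+$, this applies to all $j$.
Since $F_l^{z^+}\subset E^s$ on $\Lambda^-$, Lemma~\ref{lem:subbundle}(2) gives $w=0$.

Otherwise consider the first point of the orbit in $U_{z^+}$.
It is far from the supports of the modifications, and one of the conditions~\eqref{eq:agree} holds there.
Indeed, if $z^+=p_i$ and $l>r_i$, this is exactly the cone property of Theorem~\ref{thm:models}(2).
So at this point $F_l$ is defined and contains the solution.

Now follow the orbit backwards.
Outside the cubes we have $f=\phi$ and $A=A_0$, so $F_l$ remains defined and continues to contain the solution.
When we reach the preceding cube $U_z$, we have $l\le l_z$, and the bundle $F_{l_z}$ is defined throughout the chart.
Thus the solution leaves this cube inside $F_l\subset F_{l_z}=F^z_{l_z}$.
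By invariance it lies in $F^z_{l_z}$ during the whole visit.
If the visit is finite, the solution lies in $F_{l_z}$ at its first point, and we repeat the argument with $l_z$ in place of $l$.
After finitely many steps we arrive at $z=z^-$, where Lemma~\ref{lem:subbundle}(2) gives $w=0$.
\end{proof}

\begin{theorem}\label{thm:balls}
With $m_1,\dots,m_{k+1}$ as above and $m$ sufficiently large, $M$ has a quasi-Anosov diffeomorphism which is isotopic to the identity through diffeomorphisms preserving every face.
\end{theorem}

\begin{proof}
The map $f$ is admissible and isotopic to the identity, and it has a $(\nu+1)$-graded Morse decomposition.
Propositions~\ref{prop:flag} and~\ref{prop:formal} supply the remaining hypothesis of Theorem~\ref{thm:hprinciple}.
All the isotopies involved preserve the faces.
\end{proof}

\section{Polyhedra and cells}\label{sec:polyhedra}

\begin{theorem}\label{thm:polyhedra}
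For every $N$ there is $n_0$ with the following property.
If $P$ is a simplicial complex with at most $N$ vertices and $n\ge n_0$, then $P\times[0,1]^n$ admits an expansive homeomorphism which is isotopic to the identity.
\end{theorem}

\begin{proof}
Regard $P$ as a subcomplex of the standard simplex in $[0,1]^N$.
The map $x\mapsto x/\max_ix_i$ is a homeomorphism from $P$ onto a union of faces of the cube.
So we may assume that $P$ is a union of faces of $[-1,1]^N$.
Then
\[
\bB^{m_1}\times\dots\times\bB^{m_{k+1}}\times P\times\bB^m
\]
is a union of faces of $M$, and it is homeomorphic to $P\times[0,1]^n$ for $n=r_{k+1}+m$.
It is preserved by the diffeomorphism and the isotopy of Theorem~\ref{thm:balls}.
This diffeomorphism is expansive by Lemma~\ref{lem:qa}(3), hence so is its restriction.
The number $r_{k+1}$ depends only on $N$, and every sufficiently large $m$ is allowed.
\end{proof}

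\begin{corollary}\label{cor:cells}
The $n$-cell admits an expansive homeomorphism for every sufficiently large $n$.
Moreover, every finite complex is homotopy equivalent to a compact polyhedron with an expansive homeomorphism isotopic to the identity. \qed
\end{corollary}

\begin{remark}
Our homeomorphisms have attractors and repellers, so they are not transitive.
The threshold $n_0$ given by the proof is very large, since each $m_j$ is exponential in the length of the preceding intervals.
The argument says nothing about cells of dimension $4\le n<n_0$, and it does not decide whether the threshold in Theorem~\ref{thm:polyhedra} can be chosen independently of $P$.
\end{remark}

\begin{thebibliography}{RHUV01}

\bibitem[Bry62]{Bry}
B.~F. Bryant, \emph{Expansive self-homeomorphisms of a compact metric space}, Amer. Math. Monthly \textbf{69} (1962), 386--391.

\bibitem[Con78]{Con}
C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series in Mathematics, vol.~38, American Mathematical Society, 1978.

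\bibitem[EM02]{EM}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics, vol.~48, American Mathematical Society, 2002.

\bibitem[FR76]{FR}
J.~Franks and C.~Robinson, \emph{A quasi-Anosov diffeomorphism that is not Anosov}, Trans. Amer. Math. Soc. \textbf{223} (1976), 267--278.

\bibitem[FRH07]{FRH}
T.~Fisher and M.~A. Rodriguez~Hertz, \emph{Quasi-Anosov diffeomorphisms of 3-manifolds} (2007), arXiv:0709.0072.

\bibitem[Gro86]{Gro}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hir59]{Hirsch}
M.~W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.

\bibitem[Hir90]{Hiraide}
K.~Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. \textbf{27} (1990), 117--162.

\bibitem[JU60]{JU}
J.~F. Jakobsen and W.~R. Utz, \emph{The non-existence of expansive homeomorphisms on a closed $2$-cell}, Pacific J. Math. \textbf{10} (1960), 1319--1321.

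\bibitem[Lew89]{Lew}
J.~Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. \textbf{20} (1989), 113--133.

\bibitem[Ma\~n77]{Man77}
R.~Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. \textbf{229} (1977), 351--370.

\bibitem[Ma\~n79]{Man79}
R.~Ma\~n\'e, \emph{Expansive homeomorphisms and topological dimension}, Trans. Amer. Math. Soc. \textbf{252} (1979), 313--319.

\bibitem[MDN22]{MDN}
P.~Massot, F.~van Doorn, and O.~Nash, \emph{Formalising the $h$-principle and sphere eversion} (2022), arXiv:2210.07746.

\bibitem[Pal60]{Pal}
R.~S. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. \textbf{11} (1960), 274--277.

\bibitem[Red65]{Red}
W.~Reddy, \emph{The existence of expansive homeomorphisms on manifolds}, Duke Math. J. \textbf{32} (1965), 627--632.

\bibitem[RHUV01]{RHUV}
J.~Rodriguez~Hertz, R.~Ures, and J.~L. Vieitez, \emph{On manifolds supporting quasi Anosov diffeomorphisms} (2001), arXiv:math/0110123.

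\bibitem[SS74]{SaS}
R.~J. Sacker and G.~R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems. I}, J. Differential Equations \textbf{15} (1974), 429--458.

\bibitem[SS75]{ShS}
M.~Shub and D.~Sullivan, \emph{Homology theory and dynamical systems}, Topology \textbf{14} (1975), 109--132.

\bibitem[Sma62]{Sma62}
S.~Smale, \emph{On the structure of manifolds}, Amer. J. Math. \textbf{84} (1962), 387--399.

\bibitem[Sma67]{Sma67}
S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem[The22]{The}
M.~Theilli\`ere, \emph{Convex integration theory without integration}, Math. Z. \textbf{300} (2022), 2737--2770.

\bibitem[Utz50]{Utz}
W.~R. Utz, \emph{Unstable homeomorphisms}, Proc. Amer. Math. Soc. \textbf{1} (1950), 769--774.

\end{thebibliography}

\end{document}
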